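\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\id{\mathrm{id}}
\def\sgn{\operatorname{sgn}}
\def\wt{\operatorname{wt}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\eps{\varepsilon}
\def\sites{\mathcal S}

\begin{document}
\title{The most likely outcome of a repeated exchange shuffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exchange the cards in positions $1,2,\dots,n,1,2,\dots$ of a deck, in turn,
with cards in random positions, and stop after $t$ exchanges. Goldstein and
Moews proved that the identity is the most likely outcome when $t=n\ge18$.
We prove that, for large $n$, it is the most likely outcome for all
$18\le t\le(1+c)n$ and for no $t\ge Cn$, where $c$ and $C$ are positive
constants. For $t\ge Cn$ we estimate the probability of every permutation,
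and show that the most likely ones asymptotically solve an explicit transport
problem. We also prove that the shuffle has a cutoff at
$(0.1618\ldots)\,n\log n$ exchanges.
\end{abstract}
\maketitle

\section{Introduction}

Let $a_1,a_2,\dots$ be independent uniform elements of $[n]=\{1,\dots,n\}$.
A pointer travels cyclically through a deck of $n$ cards, and at step $s$ the
card under it is exchanged with the card in position $a_s$. Reading positions
modulo $n$, we obtain after $t$ steps the permutation
$$\pi_t=(t\ a_t)\cdots(2\ a_2)(1\ a_1).$$
Let $P_t$ be its distribution, and call $k=t/n$ the number of \emph{passes}.

One pass is the \emph{exchange shuffle}, which is studied in
\cite{RB,SS,GM,Pi}. Robbins and Bolker \cite{RB} found the minimum of $P_n$.
Goldstein and Moews \cite{GM} found the maximum, and showed that for $n\ge18$
it is attained only at the identity. For general $t$ the process is known as
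the \emph{cyclic-to-random shuffle}. Aldous and Diaconis \cite{AD} asked for
its analysis, and Mironov \cite{Mi} used it to model the cipher RC4 and
bounded its mixing time by $O(n\log n)$. Mossel, Peres and Sinclair
\cite{MPS} gave the lower bound $(0.123+o(1))n\log n$. The upper bound
$(1+o(1))n\log n$ is due to Saloff-Coste and Z\'u\~niga \cite{SZ} and to
Ganapathy \cite{Ga}. We know of no earlier result on the most likely outcome
for $t\ne n$.

In Section~\ref{smap} we attach a map on a surface to a sequence of
exchanges. We use it in Section~\ref{sid} to extend the theorem of Goldstein
and Moews: for large $n$, the identity is the unique most likely outcome
whenever $18\le t\le(1+c)n$ (Theorem~\ref{tid}). Section~\ref{sone} treats a
single card, whose bias has size $\eps_t\approx e^{-wk}$ with
$w=3.0888\ldots$. Sections~\ref{sform} and \ref{sdecay} give an exact formula
and a bound for the Fourier components of $P_t$. From these we show in
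Section~\ref{sall} that, for all $t\ge Cn$ and every permutation $\sigma$,
$$n!\,P_t(\sigma)=\bigl(1+\sgn(\sigma)(2/n-1)^t\bigr)
\exp\bigl(L_t(\sigma)+O(n\eps_t^{11/10})\bigr),$$
where $L_t(\sigma)$ is the sum of the biases of the $n$ separate cards
(Theorem~\ref{tall}). In Section~\ref{smax} we maximize the right-hand side.
This determines the most likely permutations asymptotically, and shows that
the identity is never among them (Theorem~\ref{tmax}). After a large fixed
number of passes it loses by a factor exponential in $n$. In
Section~\ref{smix} we find the mixing time: there is a cutoff at
$n\log n/(2w)$ in total variation, and at twice that time in separation
(Theorem~\ref{tmix}).

We do not decide the range $(1+c)n<t<Cn$, and we have not computed the two
constants. Throughout, $n$ is sufficiently large, and $c$ and $C$ denote
positive absolute constants that may change from line to line.

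\section{The map of a shuffle}\label{smap}

Given a sequence of $\ell$ transpositions of a $v$-element set, draw an edge
for each, and suppose that the resulting graph is connected. Ordering the
edges at each vertex by time makes the graph a \emph{map}, that is, a graph
cellularly embedded in an oriented surface. At each vertex, mark the corner
between the last edge and the first. The following facts are standard; the
walk around a face is the postman's journey of \cite{GM}.

\begin{lemma}\label{lmap}
\begin{enumerate}
\item The cycles of the product are the sequences of marked corners around
the faces. If there are $F$ cycles, the genus $g$ is therefore given by
$v-\ell+F=2-2g$.
\item There are at most $C^{\ell+1}\ell^{2g}$ unlabeled maps with $\ell$ edges
and genus $g$, where $0^0=1$. This remains true if we distinguish a vertex,
mark a corner at each vertex, direct the edges, and color the vertices and
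edges with boundedly many colors.
\end{enumerate}
\end{lemma}
\begin{proof}
Along a face, the times of the edges increase until a marked corner is
passed. So every face has a marked corner, and the walk from one marked corner
to the next follows a point through the transpositions. This proves (1).

For (2), delete the edges dual to a spanning tree of the dual map. What is
left has one face. The deleted edges are noncrossing chords of that face, so
they can be restored in at most $C^\ell$ ways. A map with one face is a plane
tree with $2g$ further edges. There are at most $C^\ell$ choices for the tree
and the places of the $4g$ further edge ends, and at most $(2\ell)^{2g}$ ways
to pair these ends. The decorations cost a factor $C^{\ell+1}$, since the
product of the positive degrees is at most $4^\ell$.
\end{proof}

\section{The identity is most likely beyond one pass}\label{sid}

Write $N_t=n^tP_t$ for the number of ways to obtain a permutation, and $N$ for
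this number when exactly one pass is made through the set being permuted. Let
$Q_j$ be the number of involutions of $[j]$ and $\mathrm{Cat}_j$ the $j$th
Catalan number. We use these facts from \cite[Sections 3 and 6]{GM}, the last
of which is due to Robbins and Bolker.
\begin{enumerate}
\item[(G1)] On $j$ points, $N(\id)=Q_j\ge\sqrt j\,Q_{j-1}$. If $j\ge18$, then
$N(\pi)<Q_j$ for all $\pi\ne\id$.
\item[(G2)] If $\pi\in S_j$ has $q$ cycles, then $N(\pi)\le Q_q4^{j-q}$.
Also $Q_q\le2^q\sqrt{q!}$.
\item[(G3)] A cycle on $j+1$ points arises in at most $\mathrm{Cat}_j$ ways
if a prescribed point is its own target, and
$N((j\ \cdots\ 2\ 1))=\mathrm{Cat}_j$.
\end{enumerate}

Suppose that $t=n+m$ with $0\le m\le n/6$. Call a position \emph{double} if
the pointer visits it twice and \emph{single} otherwise. Draw an edge from
each pointer position to its target, except at \emph{lazy} steps, where the
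two coincide. Consider a component with $j$ doubles, $i$ singles and $a$ lazy
steps, on which the product has $i+j-d$ cycles. It has $2j+i-a$ edges, so
Lemma~\ref{lmap} gives
\begin{equation}\label{eeuler}
i+a+2g=d+2.
\end{equation}
Let $I(j,i)$ be the number of ways to obtain the identity in a deck consisting
of $j$ doubles and $i$ singles.

\begin{lemma}\label{lratio}
With $s=n-m$, we have $I(m-j,s-i)\le(2/n)^j(2/\sqrt n)^i\,I(m,s)$.
\end{lemma}
\begin{proof}
We have $I(j,i)=\sum_h\binom ihA_{jh}Q_{i-h}$, where $A_{jh}$ counts the ways
to obtain the identity on $j$ doubles and $h$ singles with a double in every
component. Comparing terms and using (G1) gives $I(j,i-1)\le I(j,i)/\sqrt i$.
Since $s!/(s-i)!\ge(s/e)^i\ge(n/4)^i$, this accounts for the factor
$(2/\sqrt n)^i$.

When the product is the identity, (\ref{eeuler}) allows at most two singles
in a component. So at least $s-2m\ge n/2$ singles lie in components without
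doubles. If we add a new double and use one of these singles as both of its
targets, the product is still the identity. Hence
$I(j,s)\ge(n/2)I(j-1,s)$ for $1\le j\le m$.
\end{proof}

\begin{theorem}\label{tid}
There is a constant $c_0>0$ such that, for large $n$ and
$18\le t\le(1+c_0)n$, the identity is more likely than any other permutation.
For $n\le t\le(1+c_0)n$ we have $P_t(\sigma)=O(n^{-1/2})P_t(\id)$, uniformly
in $\sigma\ne\id$.
\end{theorem}
\begin{proof}
Let $\sigma\ne\id$, and suppose first that $t\le n$. A component containing a
position beyond $t$ is a tree directed towards that position, and yields one
cycle of $\sigma$. Let these cycles have lengths $j_1+1,j_2+1,\dots$, and let
$\sigma'$ be the rest of $\sigma$. Form $\sigma''\in S_t$ by appending to
$\sigma'$ a decreasing cycle of length $j_i$ for each $j_i>0$. By (G3),
$$N_t(\sigma)\le N(\sigma')\prod_i\mathrm{Cat}_{j_i}\le N(\sigma'').$$
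If $\sigma''\ne\id$, this is less than $Q_t=N_t(\id)$ by (G1). If
$\sigma''=\id$, some $j_i$ equals $1$ and the middle term is at most $Q_{t-1}$.

Now let $t=n+m$ with $m\le c_0n$. Give a component with $j$ doubles and $i$
singles the weight $(2/n)^j(2/\sqrt n)^i$. For a point $x$ moved by $\sigma$,
sum the weights of all possible components that contain $x$ and on which the
product agrees with $\sigma$. Let $Y$ be the largest such sum. Choose the
components that meet the support of $\sigma$ one at a time, each through the
least moved point not yet covered. The rest of the deck must yield the
identity, so by Lemma~\ref{lratio}
$$N_t(\sigma)\le(Y+Y^2+\cdots)N_t(\id).$$
It suffices to prove that $Y=O(n^{-1/2})$.

Fix $i$, $j$, $a$, $g$, and the number $j_0$ of doubles in the component that
$\sigma$ fixes. Put $v=i+j$ and $b=i+a+2g$. By (\ref{eeuler}), $b=d+2\ge3$. At
most $2d$ vertices are moved, so $v\le2d+i+j_0\le3b+j_0$. The component is
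determined by its directed map, with edges colored by pass, and the labels of
its vertices. As $\sigma$ is known, one label in each face determines the
others. The face of $x$ needs no choice, and $j_0$ faces allow at most $m$
choices each. So there are at most $n^{v-d-1}c_0^{j_0}$ labelings, and by
Lemma~\ref{lmap} these components have total weight at most
\begin{equation}\label{ecomp}
C^v\,n^{1-i/2-a}(\ell/n)^{2g}c_0^{j_0},\qquad \ell\le2j+i.
\end{equation}
If $v\le\sqrt n$, then (\ref{ecomp}) is at most
$C^vn^{1-b/2}c_0^{j_0}\le c_0^{-3}n^{-1/2}(Cc_0^{1/3})^v$. If $v>\sqrt n$ and
$i\le c_0n$, then $\ell\le3c_0n$ and it is at most $n(Cc_0^{1/3})^v$. If
$i>c_0n$, then $v\le2i$ and it is at most $n(Cn^{-1/4})^v$. There are at most
$C^v$ choices of the parameters for each $v$. Taking $c_0$ small and summing
gives $Y=O(n^{-1/2})$.
\end{proof}

\section{The motion of one card}\label{sone}

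The eigenvalues for one card were found in \cite{MPS}. We need a uniform
expansion of
$$K_t(x,y)=n\Pr(\pi_t(x)=y)-1.$$
Put $f(z)=(e^z-1)/z=\int_0^1e^{zs}ds$. The nonzero solutions of $f(z)=1$ are
nonreal, and have $\Re z>0$ and $f'(z)=1$. For them, $\Re z$ determines
$|\Im z|$ through $|1+z|=e^{\Re z}$. Hence one conjugate pair has the least
real part. It is $\zeta,\bar\zeta$, where
$\zeta=2.0888\ldots+7.4614\ldots i$. Let $\zeta_n=\zeta+O(1/n)$ be the nearby
solution of $f_n(z)=1$, where $f_n(z)=(n-1)^{-1}\sum_{j=1}^{n-1}e^{jz/n}$.
Define
$$w=1+\Re\zeta,\qquad \eps=\eps_t=(1-1/n)^te^{-k\Re\zeta_n},\qquad
\theta=\theta_t=k\Im\zeta_n.$$
Thus $\eps=e^{-(w+O(1/n))k}$, and in particular $e^{-4k}\le\eps\le e^{-3k}$.
Finally, let
$$\Phi_\theta(\xi,\upsilon)=2\Re\Bigl(e^{-i\theta}\zeta^{-1}
(e^{\zeta\xi}-1)(e^{\zeta(1-\upsilon)}-1)\Bigr),$$
and define $\tilde y\in[n]$ by $\tilde y\equiv y-t$ modulo $n$. From now on,
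$o(1)$ tends to zero as both $n$ and $k$ tend to infinity, at any relative
rate.

\begin{lemma}\label{lone}
For $t\ge3n$ we have $|K_t(x,y)|\le C\eps$ and, uniformly in $x$ and $y$,
$$K_t(x,y)=\eps\bigl(\Phi_\theta(x/n,\tilde y/n)+o(1)\bigr).$$
\end{lemma}
\begin{proof}
Once the pointer reaches a card, its position is uniform. Until then, it jumps
to the pointer with probability $1/n$ at each step. To escape, it must first
jump before step $x$, and then at intervals of at most $n-1$ steps. Let $u_m$
be the probability that a random walk from $0$ with steps uniform on $[n-1]$
visits $m$. Up to a term independent of $y$, we get
\begin{equation}\label{erenew}
\Pr(\pi_t(x)=y)=\frac{(1-1/n)^t}{n-1}\sum_{s=1}^{x-1}u_{t-n+\tilde y-s}.
\end{equation}
We have $\sum u_me^{mz/n}=1+f_n+f_n^2/(1-f_n)$, so for $m\ge n$,
$$nu_m=\frac1{2\pi i}\int_{-1-i\pi n}^{-1+i\pi n}
\frac{e^{-mz/n}f_n(z)^2}{1-f_n(z)}\,dz.$$
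Move the contour to $\Re z=\beta$, with $\beta$ fixed and slightly larger than
$\Re\zeta$. The horizontal sides cancel by periodicity. In the rectangle
crossed, $|f_n(z)|\le C/(1+|z|)$, and $f_n\to f$ locally uniformly. By
Hurwitz's theorem the only poles are $0$, $\zeta_n$ and $\bar\zeta_n$. Thus
$$nu_m=2+2\Re\bigl(e^{-m\zeta_n/n}/f_n'(\zeta_n)\bigr)+O(e^{-\beta m/n}),
\qquad f_n'(\zeta_n)\to1.$$
Substitute this in (\ref{erenew}), subtract the mean over $y$, and use
$\int_0^1e^{\zeta(1-\upsilon)}d\upsilon=1$.
\end{proof}

\section{A formula for each level}\label{sform}

For either sign, work in the group algebra of $S_n$ with
$$T_i=\sum_{j\ne i}(i\ j)\pm1,\qquad\alpha=1\mp1,\qquad\nu=n-\alpha,\qquad
W_t=\nu^{-t}T_t\cdots T_1.$$
With the upper sign, $W_t=\sum_\sigma P_t(\sigma)\sigma$. Let $S^\lambda$ be
the irreducible representation with character $\chi_\lambda$ and dimension
$d_\lambda$. Its \emph{level} is $n-\lambda_1$. Put
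$$\rho^\pm_{t,r}(\sigma)=\sum_{\lambda_1=n-r}d_\lambda
\chi_\lambda(\sigma^{-1}W_t),\qquad b_t(\sigma)=\sgn(\sigma)(2/n-1)^t.$$
We omit the sign in statements that hold for both. By Fourier inversion,
$\rho_t=n!P_t$ is the sum of all the $\rho^+_{t,r}$. The sign character
carries $T_i^+$ to $-T_i^-$, so the conjugates of the partitions of level $r$
contribute $b_t\rho^-_{t,r}$ to $\rho_t$. We have $\rho_{t,0}=1$, and
$\rho^+_{t,1}$ equals
$$L_t(\sigma)=(1-1/n)\sum_xK_t(x,\sigma(x)).$$

Fix $\sigma$ and $t\ge3n$. A \emph{configuration} on the \emph{tokens}
$1,\dots,p$ consists of the following.
\begin{enumerate}
\item A permutation $\phi$ of the tokens, and distinct \emph{tags} from $[n]$
on some of its fixed points.
\item A division of the tokens into \emph{ghosts} and \emph{real} tokens, and
pairwise disjoint \emph{itineraries} for the real ones. An itinerary is a
sequence of integer times $s_0<s_1<\dots<s_j$ with $-n<s_0\le0<s_1$, with
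$t-n<s_j\le t$, and with gaps at most $n$. It starts at position $s_0$ and
ends at position $s_j$, modulo $n$. The times $s_1,\dots,s_j$ are its
\emph{events}. An event is a \emph{stay} if the gap before it is $n$, and a
\emph{jump} otherwise.
\item For each stay, either another token as its \emph{partner}, or no
partner.
\end{enumerate}
Place token $a$ in row $a$ of a board. Move each token $a$ to row $\phi(a)$,
using $j-1$ exchanges for each $j$-cycle, by a fixed rule depending only on
the relative order of the tokens. Then, in order of time, let each stay that
has a partner exchange the rows of the two tokens. Call all these exchanges
\emph{links}, and let $h(a)$ be the final row of $a$, so that $h^{-1}$ is the
product of the links. We require one more condition.
\begin{enumerate}
\item[(4)] If $a$ is real, then so is $h(a)$, and $a$ ends at $\sigma(x)$,
where $x$ is the start of $h(a)$.
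\end{enumerate}

A \emph{cluster} $P$ is a configuration whose links connect its $p=p(P)\ge1$
tokens. Its set of \emph{sites} $\sites(P)$ is the disjoint union of its tags
and its itineraries. If it has $J$ events and $\ell_0$ stays without partners,
put
$$\wt(P)=\pm\alpha^{\ell_0}\nu^{-J}/p!.$$
The sign is that of $h$ on the real tokens, times $-1$ for each untagged
token, each ghost and each stay. A \emph{family} is a list $P_1,\dots,P_j$ of
clusters with disjoint sets of sites. In sums over families it is always
counted with a factor $1/j!$.

\begin{proposition}\label{pform}
For $1\le r\le n/2$,
$$\rho_{t,r}(\sigma)=\sum(1-r/\nu)^{t-J}\prod_i\wt(P_i),$$
summed over families with $r$ tokens in all, where $J$ is the total number of
events.
\end{proposition}
\begin{proof}
Take the exterior algebra on symbols $e_{ay}$, with $a\in[r]$ and $y\in[n]$,
and set the product of two symbols in the same row or column equal to zero.
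Its part $\mathcal C^j$ of degree $j$ is spanned by the placements of $j$
nonattacking rooks. Left multiplication $\partial$ by $\sum e_{ay}$ makes it
the augmented cochain complex of the chessboard complex. For $n\ge2r-1$ the
cohomology vanishes below degree $r$ \cite{BLVZ}, and in degree $r$ it is the
$S_n\times S_r$-module $\bigoplus_{\mu\vdash r}S^{(n-r,\mu)}\otimes S^{\mu'}$
\cite{FH}.

Define $H_i(e_{ai}\omega')=\omega'$ on placements that use column $i$, and
$H_i=0$ on the others. Put $B_i=T_i-\partial H_i-H_i\partial$. This commutes
with $\partial$ and with $S_r$, and acts as $T_i$ on cohomology. We compute it
on a placement $\omega$ of $j$ rooks. If column $i$ is empty, then
$(\partial H_i+H_i\partial)\omega=(r-j)\omega$, and so
\begin{equation}\label{eb1}
B_i\omega=(\nu-r)\omega+\sum_{\text{rooks}}
(\omega\text{ with that rook moved to column }i).
\end{equation}
If $\omega=e_{ai}\omega'$, then
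$(\partial H_i+H_i\partial)\omega=\omega+\sum_ye_{ay}\omega'
+\sum_be_{bi}\omega'$, summed over the empty columns $y$ and empty rows $b$.
Exchanging the columns of two rooks is the negative of exchanging their rows.
Hence, with $(a\ b)$ acting on rows,
\begin{equation}\label{eb2}
B_i\omega=-\alpha\omega-\sum_{b\ne a}(a\ b)\omega.
\end{equation}

For $\phi\in S_r$, the Hopf trace formula gives
$$\sum_\mu\chi_{\mu'}(\phi)\chi_{(n-r,\mu)}(\sigma^{-1}W_t)
=\nu^{-t}\sum_j(-1)^{r-j}\operatorname{tr}_{\mathcal C^j}
(\sigma^{-1}B_t\cdots B_1\phi).$$
Applied to $\phi$ alone, it gives
$$\sum_\mu\chi_{\mu'}(\phi)d_{(n-r,\mu)}
=\sum_{A\subseteq\operatorname{Fix}\phi}(-1)^{r-|A|}\frac{n!}{(n-|A|)!}.$$
Multiply these equations and average over $\phi$. By orthogonality, the left
side becomes $\rho_{t,r}(\sigma)$. On the right, the second equation supplies
the tags. Expand the first by (\ref{eb1}) and (\ref{eb2}), regarding rooks as
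real tokens and empty rows as ghosts. A move in (\ref{eb1}) is a jump, a term
of (\ref{eb2}) is a stay, and a step with no event contributes $1-r/\nu$.
Condition (4) selects the diagonal terms. We obtain $1/r!$ times a sum over
configurations on $r$ tokens, and splitting each into its clusters completes
the proof.
\end{proof}

\begin{lemma}\label{lcluster}
There is a constant $\delta_0>0$ such that, for $k\ge3$ and
$p\le\delta_0n/k$,
$$\sum_{p(P)=p}|\wt(P)|\,1.02^{|\sites(P)|}\le n(Ce^{k/10})^p.$$
The factor $n$ may be omitted if we sum only over clusters containing a given
site, or if $p=1$ and we sum only over clusters containing a stay.
\end{lemma}
\begin{proof}
The links of a cluster form a map on its tokens. The \emph{skeleton} of the
cluster is this labeled map, together with the following data: which links
come from $\phi$; which end of each other link is the token that stays; where
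the stays without partners fall among the stays of each token; which tokens
are tagged and which are real; and which cycles of $h$ are \emph{pure},
meaning that they consist of real tokens that never jump. The skeleton
determines $h$. With the tags and itineraries, it determines the cluster.

Fix a skeleton. To sum over itineraries, temporarily give a stay the weight
$1.02/100$, and a jump after a gap $j$ the weight $1.02e^{-j/(10n)}/\nu$. The
weights of all possible gaps add up to less than $0.99$. Let $\Gamma(s,s')$ be
the total weight of the sequences of gaps leading from $s$ to $s'$. Its row
and column sums are at most $100$. Splitting at the first jump shows that the
sequences containing a jump contribute at most $C/n$ to each entry.

Consider a cycle of $h$ with $j$ real tokens, and require a given one to pass
through a given time. By (4), the sum over the itineraries of the cycle is
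bounded by an entry of a product of $j+1$ submatrices of $\Gamma$ and some
permutation matrices. It is thus at most $C^j$. If the cycle is not pure, one
factor must contain a jump, and the sum is at most $C^j/n$. Without the
requirement these bounds are multiplied by $n$, as we see by summing over the
start of one token. Restoring the true weights costs at most $Ce^{k/10}$ for
each token and $C/n$ for each stay.

Suppose that there are $\ell$ links and $q$ pure cycles, and that the genus is
$g$. Put $m=\ell+\ell_0$. By Lemma~\ref{lmap}, there are at most
$p!\,C^{p+m}\ell^{2g}$ such skeletons. The untagged tokens are at least as
many as the links from $\phi$, and each tag has at most $n$ values. So these
skeletons contribute at most
$$n(Ce^{k/10})^p\,C^m\ell^{2g}n^{-x},\qquad\text{where }x=m-p-q+1.$$
If $h$ has $F$ cycles, then $2g=\ell-p+2-F\le x+1-(F-q)$. Also $x>m-2p$. We
have $x\ge0$: if $F>q$ this follows from the first inequality, and if $F=q$,
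every token has at least three stays and it follows from the second. Finally,
$m\le(k+2)p\le2\delta_0n$. Therefore, for small $\delta_0$,
$$C^m\ell^{2g}n^{-x}\le(2C)^m(m/n)^x\le(2C)^{2p}(4C\delta_0)^x
\le(4C)^{2p}2^{-m}.$$
The number of choices of $\ell$, $q$ and $g$ can be absorbed in $C^{p+m}$ at
the outset. Summing over $m$ proves the first claim.

Prescribing a tag or a time saves a factor $n$, at the cost of choosing one of
the $p$ tokens. If $p=1$ and there is a stay, then $x\ge1$, and we keep one
factor $m/n$ in the last display. This proves the other claims.
\end{proof}

\section{The decay of each level}\label{sdecay}

We now show that level $r$ decays nearly as fast as $r$ independent cards
would.

\begin{lemma}\label{lblock}
For each $\eta\in(0,1)$ there are $\delta>0$ and an integer $k_1\ge3$ such
that, for large $n$, the operator norm of $W_{k_1n}$ on each $S^\lambda$ of
level $r\le\delta n$ is at most $\eps_{k_1n}^{(1-\eta)r}$.
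\end{lemma}
\begin{proof}
Put $t=k_1n$ and $u=\nu-r$, with $r\ge1$. In this proof the constants in
$O(\cdot)$ may depend on $k_1$. Let $\mathcal H$ be the space of functions on
$[n]^r$ that vanish when two coordinates agree and sum to zero in each
coordinate. It is dual to the top cohomology above, so it contains every
$S^\lambda$ of level $r$. For $\psi\in\mathcal H$ we estimate $\psi(W_tx)$,
where $x$ has distinct coordinates and $\psi$ is extended linearly.

We may replace $T_i$ by $B_i$. Thus $\psi(W_tx)$ is $(u/\nu)^t$ times a sum
over disjoint itineraries starting at $x$, and over partners, of
$(-\alpha)^{\ell_0}u^{-J}$ times $\psi$ at the permuted endpoints. Drop the
condition of disjointness, ordering simultaneous stays by token. Restore it by
inserting, for each step $s$, the factor
$$\sum_{Y_s}(-1)^{|Y_s|-1}(|Y_s|-1),$$
where $Y_s$ runs over sets of tokens having an event at $s$. If there are $j$
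such tokens, this factor is $1$ for $j\le1$ and $0$ otherwise, and the
absolute values of its terms sum to at most $3^j$. The terms with $|Y_s|=1$
vanish. Expand, and let $U$ be the set of tokens that have a stay or belong to
some $Y_s$.

Fix $U$, its itineraries, their partners and the sets $Y_s$. This fixes the
permutation of the coordinates of $\psi$. Each token outside $U$ ranges freely
over itineraries without stays, and so applies a certain matrix to one
coordinate. If $u$ were $n-1$, this matrix would act on functions with sum
zero as $(1-1/n)^{-t}K_t/n$, by (\ref{erenew}). The change from $n-1$ to $u$
adds a nonnegative matrix with row sums at most
$(1+1/u)^t-(1+1/(n-1))^t=O(\delta)$. By Lemma~\ref{lone}, each token outside
$U$ multiplies the supremum norm by at most $Ce^{-k_1\Re\zeta_n}+O(\delta)$.

We claim that the data for a given $U$ of size $j\ge1$ have total absolute
weight $O(\sqrt\delta)^j$. We may give each jump the weight $3/u$ and each
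stay the weight $3(r+1)/u$. An itinerary with a given start is determined by
its jumps. So, even with an extra factor $e$ for each event, these itineraries
have total weight $O(1)$, and those with a stay or with an event in a given
set $Z$ have total weight $O(\delta+|Z|/n)$. Each token of $U$ has a stay or
shares an event with another. In either the increasing or the decreasing order
of $U$, then, at least $j/2$ tokens have a stay or share an event with an
earlier token. Choose these tokens, in at most $2^j$ ways, and sum from the
last token to the first. If token $b$ has $J_b$ events, the set $Z$ of events
of earlier tokens has $|Z|\le j\prod_be^{J_b/j}$, the product being over
those tokens. Since $j\le\delta n$, each chosen token gains a factor
$O(\delta)$, while each token $b$ collects at most $e^{J_b}$ in all. This
proves the claim.

Summing over $U$, we see that the supremum norm on $\mathcal H$ is multiplied
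by at most
$$e^{-k_1r}\bigl(Ce^{-k_1\Re\zeta_n}+O(\sqrt\delta)\bigr)^r.$$
This is at most $\eps_t^{(1-\eta)r}$ if we take $k_1$ large and then $\delta$
small. The adjoint $W_t^*$ is conjugate to $W_t$ by the reversal of the deck,
so it obeys the same bound. The product of the two bounds controls the
spectral radius of $W_t^*W_t$, which is the square of the operator norm.
\end{proof}

Norms of functions on $S_n$ will refer to the uniform probability measure.

\begin{proposition}\label{plevel}
For each $\eta\in(0,1)$ there are $\delta>0$ and $C_\eta$ such that, for large
$n$, $t\ge6n$ and $1\le r\le\delta n$,
\begin{equation}\label{elevel}
\|\rho_{t,r}\|_\infty\le(C_\eta n\eps^{1-\eta}/r)^r,\qquad
\|\rho_{t,r}\|_2^2\le(C_\eta n\eps^{2-2\eta}/r)^r.
\end{equation}
Moreover, with $\rho^\pm_{\rm low}=\sum_{r\le\delta n}\rho^\pm_{t,r}$,
\begin{equation}\label{erest}
\|\rho_t-\rho^+_{\rm low}-b_t\rho^-_{\rm low}\|_\infty
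\le32^n(1-\delta)^{t-2n}.
\end{equation}
\end{proposition}
\begin{proof}
Take $\delta<\min(\delta_0/3,1/3)$ as in Lemma~\ref{lblock}. By
Proposition~\ref{pform} and Lemma~\ref{lcluster}, $|\rho_{3n,r}|$ is at most
the coefficient of $z^r$ in $\exp(n\sum_{p\ge1}(Cz)^p)$. Setting $Cz=r/n$
shows that $\|\rho_{3n,r}\|_\infty\le(Cn/r)^r$. Now $\rho_{3n,r}$ is an
orthogonal projection of $\sum_j\rho_{3n,j}$, whose $L^1$ norm is at most
$(n/\nu)^{3n}\le C$. Pairing these two functions and using Plancherel's
formula gives
$$\sum_{\lambda_1=n-r}d_\lambda\|W_{3n}\|_{{\rm HS},\lambda}^2
=\|\rho_{3n,r}\|_2^2\le(Cn/r)^r.$$

On $S^\lambda$, the eigenvalues of $\sum_{j\ne i}(i\ j)$ are contents of boxes
of $\lambda$ \cite{FOW}, so they lie in $[1-\lambda_1',\lambda_1-1]$. In
particular, a single step has norm at most $1$ at level $r$. Any block of
consecutive steps is conjugate to an initial block of the same length. So, by
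Lemma~\ref{lblock}, a block of at least $t-6n$ steps has norm at most
$(C_\eta\eps^{1-\eta})^r$. Splitting off the first $3n$ steps gives the second
bound in (\ref{elevel}). Splitting off the last $3n$ as well and applying the
Cauchy--Schwarz inequality gives the first.

The partitions left over in (\ref{erest}) have
$\lambda_1,\lambda_1'<(1-\delta)n$. For them, as in \cite{SZ}, we use only
that each step has norm at most $1-\delta$. Splitting off a pass at each end
bounds their contribution by $\|\rho_n\|_2^2(1-\delta)^{t-2n}$. If $\pi$ has
$q$ cycles, (G2) gives $N(\pi)^2\le16^nq!$. Also $\sum_\pi q!\le2^nn!$, since
an ordered list of cycles can be written as a word cut into pieces. Hence
$\|\rho_n\|_2^2\le32^n(n!)^2/n^{2n}\le32^n$.
\end{proof}

\section{The probability of every permutation}\label{sall}

For bounded $k$, the terms $\rho_{t,r}(\sigma)$ can be exponentially larger
than their sum. We control the cancellation by showing that, up to a
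negligible error, their generating function has no zeros in a large disk. The
proof adapts Dobrushin's induction on ratios of partition functions \cite{Do}
to the factor $(1-r/\nu)^{t-J}$, which couples all the clusters. Put
$r_0=\lfloor\delta_0n/k\rfloor$ and $R=e^{k/2}$.

\begin{lemma}\label{lzero}
For $C\le k\le\log n$ and each $\sigma$, there is a real polynomial $\Lambda$
with $\Lambda(0)=0$ such that, for complex $|z|\le R$,
$$\sum_{r\le r_0}\rho_{t,r}(\sigma)z^r=e^{\Lambda(z)}+O(e^{-cn/k}).$$
\end{lemma}
\begin{proof}
Allow only clusters with $p\le r_0$, and let $|z|\le2R$. Call
$|P|=p+|\sites(P)|$ the \emph{size} of $P$, and put $[P]=\wt(P)z^py^{|P|}$,
where $y$ is a formal variable. Call the sites that are times in $[1,t]$
\emph{steps}. For a set $X$ of sites and a vector $m$ of nonnegative integers
indexed by the steps, define
$$\Xi(X,m)=\sum\prod_i[P_i]\prod_s\Bigl(1-\frac{m_s+r}\nu\Bigr).$$
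The sum is over families avoiding $X$, with $r$ their number of tokens. The
last product is over the steps that are neither in $X$ nor used by the family.
Let $D=\lfloor n/1000\rfloor$ and $\gamma=1/300$, and use the
submultiplicative seminorms $\|\sum c_jy^j\|_{(d)}=\sum_{j\le d}|c_j|1.01^j$.
We claim that
\begin{equation}\label{eind}
\Bigl\|\frac{\Xi(X,m)}{\Xi(X\cup v,m)}-1\Bigr\|_{(d)}\le\gamma
\qquad\text{if }v\notin X,\quad|X|\le D-d,\quad\max_sm_s\le D-d.
\end{equation}
The constant term of the ratio is $1-m_v/\nu$ if $v$ is a step and $1$
otherwise, and $m_v/\nu\le\gamma/3$. So (\ref{eind}) holds for $d=0$.

Assume it below $d$. We first show that, if $|X'|\le D-d+1$,
$\max m_s\le D-d$ and $|P|\le d$, then
\begin{equation}\label{ekey}
\Bigl\|\frac{\Xi(X'\cup\sites(P),m+p)}{\Xi(X',m)}\Bigr\|_{(d-|P|)}
\le(1+2\gamma)^{|\sites(P)|}e^{-0.9kp},
\end{equation}
where $p$ is added to every entry of $m$. Add the sites of $P$ one at a time,
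and then raise the entries of $m$ one unit at a time. All the sets and vectors
met satisfy the conditions of (\ref{eind}) in degree $d-|P|$. The reciprocal
of the ratio in (\ref{eind}) is within $2\gamma$ of $1$, so each new site
costs at most $1+2\gamma$. Let $X''=X'\cup\sites(P)$. Raising $m_s$ does
nothing if $s\in X''$, and otherwise subtracts $\Xi(X''\cup s,m)/\nu$ from
$\Xi(X'',m)$. The latter multiplies it by a series of norm at most
$1-(1-2\gamma)/\nu$. This happens at least $p(t-D)$ times, which proves
(\ref{ekey}).

If $v$ is a step, separating the families that use $v$ from the others gives
\begin{align*}
\Xi(X,m)={}&\Bigl(1-\frac{m_v}\nu\Bigr)\Xi(X\cup v,m)
+\sum_{v\in\sites(P)}[P]\,\Xi(X\cup\sites(P),m+p)\\
&-\sum_{v\notin\sites(P)}\frac p\nu[P]\,\Xi(X\cup v\cup\sites(P),m+p),
\end{align*}
where $P$ avoids $X$. If $v$ is not a step, the same holds without the term
$m_v/\nu$ and without the last sum. Divide by $\Xi(X\cup v,m)$, and apply
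(\ref{ekey}) and Lemma~\ref{lcluster}, noting that $1.01(1+2\gamma)<1.02$. The
two sums contribute at most $\sum_{p\ge1}(Ce^{-0.3k})^p$, which is less than
$\gamma/2$ for large $k$. This proves (\ref{eind}).

Write $\Xi=\Xi(\emptyset,0)$. Since
$y\,\partial\Xi/\partial y=\sum_P|P|\,[P]\,\Xi(\sites(P),p)$, the same
estimates give $\|\log\Xi\|_{(D)}\le Cne^{-0.3k}$. Let $\Lambda(z)$ be the sum
of the coefficients of $\log\Xi$ up to degree $D$ in $y$. Then
$e^{\Lambda(z)}$ differs from the sum of the coefficients of $\Xi$ up to
degree $D$ by at most $1.01^{-D}\exp(Cne^{-0.3k})$.

The latter sum counts families of total size at most $D$, whereas
$\sum_{r\le r_0}\rho_{t,r}z^r$ counts families with at most $r_0$ tokens. In
both cases $r\le D$, so $(1-r/\nu)^{t-J}\le e^{-kr}1.002^J$. By
Lemma~\ref{lcluster}, these families have total absolute weight at most
$\exp(Cne^{-0.3k})$ even at $|z|=2R$ and $y=1.01$. So for $|z|\le R$ the two
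sums differ by at most $(1.01^{-D}+2^{-r_0})\exp(Cne^{-0.3k})$. For large $k$,
both errors are $O(e^{-cn/k})$.
\end{proof}

\begin{theorem}\label{tall}
For large $n$, all $t\ge Cn$ and all $\sigma\in S_n$,
$$n!\,P_t(\sigma)=(1+b_t(\sigma))
\exp\bigl(L_t(\sigma)+O(n\eps_t^{11/10})\bigr),$$
with an absolute implied constant.
\end{theorem}
\begin{proof}
Put $E=n\eps^{11/10}$, and use Proposition~\ref{plevel} with $\eta=1/40$. We
first show that
\begin{equation}\label{elow}
\rho^\pm_{\rm low}=\exp(\rho^\pm_{t,1}+O(E)),\qquad
|\rho^-_{t,1}-L_t|\le C\min(1,n\eps^{1-\eta}).
\end{equation}
If $k>\log n$, then $n\le\eps^{-1/3}$, so $n\eps^{1-\eta}$ is small and its
square is at most $E$. In this case (\ref{elow}) follows from (\ref{elevel}).

Let $k\le\log n$. By (\ref{elevel}) and Lemma~\ref{lzero}, we have
$\Re\Lambda\le Cn\eps^{1-\eta}R$ on $|z|\le R$. By Carath\'eodory's
inequality, the coefficient of $z^j$ in $\Lambda$ is
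$O(n\eps^{1-\eta}R^{1-j})$. As $1/R\le\eps^{1/8}$, this gives
$\Lambda(1)=\Lambda'(0)+O(E)$. Cauchy's estimate gives
$\Lambda'(0)=\rho_{t,1}+O(e^{-cn/k})$. By (\ref{elevel}), the levels from
$r_0+1$ to $\delta n$ contribute $O(2^{-r_0})$. This and the error in
Lemma~\ref{lzero} are $O(\eps^2e^{\Lambda(1)})$, because
$|\Lambda(1)|\le Cn\eps^{1-\eta}$ and $k$ is large. The first part of
(\ref{elow}) follows.

For the second part we need only the bound $C$. Compare the two signs in
Proposition~\ref{pform} with $r=1$. A cluster without stays contributes
$\pm(1-1/\nu)^t(\nu-1)^{-J}$, and passing from $\nu=n$ to $\nu=n-2$ multiplies
this by $1+O(1.01^Jk/n)$. Also $(1-1/\nu)^{t-J}\le e^{-k}1.002^J$. By
Lemma~\ref{lcluster}, these changes total $O(ke^{-0.9k})$, and the clusters
with stays total $O(e^{-0.9k})$. This proves (\ref{elow}).

For large $k$, the error (\ref{erest}) is at most
$e^{-\delta t/2}\le\eps^2\rho^+_{\rm low}$. Recall that
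$|b_t|\le e^{-2k}\le\eps^{1/2}$. If $E\le1$, then (\ref{elow}) gives
$\rho_t=e^{L_t}(1+b_t+O(E))$, as required. If $E>1$, we must show that
$\rho_t=e^{L_t+O(E)}$. The upper bound follows from (\ref{elow}). So does the
lower bound if $b_t(\sigma)>0$. It also follows if $E\le ck$ with $c$ small,
since then $|b_t|\rho^-_{\rm low}\le\rho^+_{\rm low}/2$.

In the remaining case, $b_{t-1}(\sigma)>0$ and $\log n\le\log E+5k=O(E)$. A
lazy last step gives
$$\rho_t(\sigma)\ge\rho_{t-1}(\sigma)/n\ge\exp(L_{t-1}(\sigma)-O(E)).$$
Finally, $L_t(\sigma)$ is an average of values of $L_{t-1}$ at permutations
within one transposition of $\sigma$. By Lemma~\ref{lone} it differs from
$L_{t-1}(\sigma)$ by $O(\eps)$. This completes the proof.
\end{proof}

\section{The most likely permutation after many passes}\label{smax}

A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform
marginals. Let $M(\theta)$ be the maximum of $\int\Phi_\theta\,d\mu$ over all
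permutons $\mu$. It is continuous in $\theta$. It is also positive: the
nonzero function $\Phi_\theta$ has integral zero in each variable, so we may
take $\mu$ with density $1+c\Phi_\theta$.

For $0<\tau\le1$, let $\mu_\tau$ be the permuton carried by
$\upsilon\equiv\xi-\tau$ modulo $1$. In the coordinates of Lemma~\ref{lone},
the identity corresponds to $\mu_\tau$ with $\tau\equiv k$ modulo $1$.

\begin{lemma}\label{lrot}
There is $c>0$ such that $\int\Phi_\theta\,d\mu_\tau\le M(\theta)-c$ for all
$\theta$ and $\tau$.
\end{lemma}
\begin{proof}
The integral is continuous and periodic in both parameters. By compactness, it
suffices to show that $\mu_\tau$ is never optimal. Up to functions of one
variable, $\Phi_\theta(\xi,\upsilon)$ equals $G(\xi-\upsilon)$, where
$G(v)=2\Re(e^{-i\theta}e^{\zeta(1+v)}/\zeta)$. Since $e^\zeta=1+\zeta$,
\begin{equation}\label{edelay}
G'(v)=G(v+1)-G(v).
\end{equation}
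Suppose that $\mu_\tau$ is optimal. Its support is then cyclically monotone
\cite[Theorem 5.10]{Vi}: for finitely many points of the support, permuting
the second coordinates cannot increase the sum of the values of $\Phi_\theta$.
Put $v_0=\tau-1$. The support contains $(\xi,\xi-v_0)$ for $0\le\xi\le\tau$,
so for every cyclic sequence $\xi_1,\dots,\xi_j$ in $[0,\tau]$,
\begin{equation}\label{ecyc}
\sum_iG(v_0+\xi_i-\xi_{i+1})\le jG(v_0).
\end{equation}
Small differences $(h,-h)$ give $G''(v_0)\le0$. If $G''(v_0)=0$, the
differences $(h,h,-2h)$, with $h$ of either sign, give $G'''(v_0)=0$. These
two derivatives cannot both vanish, as $\zeta$ is not real. So $G''(v_0)<0$.
By (\ref{edelay}), this says that $G'(\tau)<G'(\tau-1)$.

We derive the opposite inequality. If $\tau<1$, the points $(\tau,1)$ and
$(\tau+h,h)$ are in the support for small $h>0$. Hence
$G(\tau-h)+G(\tau-1+h)\le G(\tau)+G(\tau-1)$, and so $G'(\tau-1)\le G'(\tau)$.
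If $\tau=1$, use (\ref{ecyc}) with one difference $v$ and many equal negative
ones to get $G(v)\le G(0)+vG'(0)$ on $[0,1]$. By (\ref{edelay}), equality
holds at $v=1$, so $G'(0)\le G'(1)$. In both cases we have a contradiction.
\end{proof}

\begin{theorem}\label{tmax}
For large $n$ and all $t\ge Cn$, the identity is not the most likely
permutation. In fact,
$$P_t(\id)\le e^{-cn\eps_t}\max_\sigma P_t(\sigma).$$
As $n$ and $t/n$ tend to infinity,
\begin{align*}
n!\max P_t&=\bigl(1+(1-2/n)^t\bigr)
\exp\bigl((M(\theta_t)+o(1))\,n\eps_t\bigr),\\
n!\min P_t&=\bigl(1-(1-2/n)^t\bigr)
\exp\bigl(-(M(\theta_t+\pi)+o(1))\,n\eps_t\bigr),
\end{align*}
and every most likely permutation $\sigma$ satisfies
\begin{equation}\label{eopt}
\frac1n\sum_x\Phi_{\theta_t}\bigl(x/n,\widetilde{\sigma(x)}/n\bigr)
=M(\theta_t)+o(1).
\end{equation}
\end{theorem}
\begin{proof}
For any $\sigma$, let $V(\sigma)$ be the left side of (\ref{eopt}). By
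Theorem~\ref{tall} and Lemma~\ref{lone},
$$n!\,P_t(\sigma)=(1+b_t(\sigma))\exp\bigl((V(\sigma)+o(1))n\eps\bigr).$$
Cut $[0,1]^2$ into $n^2$ equal squares. Birkhoff's theorem on doubly
stochastic matrices then shows that $\max V=M(\theta)+O(1/n)$. A transposition
changes $V$ by $O(1/n)$, so the same holds among permutations of either sign.
This gives the formula for the maximum, and (\ref{eopt}). The minimum is
similar, since $\Phi_{\theta+\pi}=-\Phi_\theta$. By Lemma~\ref{lrot}, some
even $\sigma$ has $V(\sigma)\ge V(\id)+c$. It has $b_t(\sigma)=b_t(\id)$, so
the first assertion holds once $n$ and $k$ are large enough.
\end{proof}

\noindent{\it Remark.} We expect that for each integer $k\ge2$ the identity is
not the most likely outcome of $k$ passes when $n$ is large.
Theorem~\ref{tmax} proves this for all but finitely many $k$. Our estimates do
not reach the remaining values.

\section{The mixing time}\label{smix}

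The total variation distance from $P_t$ to the uniform distribution is
$\frac12\|\rho_t-1\|_1$, the separation is $1-\min\rho_t$, and the uniform
distance is $\|\rho_t-1\|_\infty$. None of them increases with $t$.

\begin{theorem}\label{tmix}
Let $n\to\infty$.
\begin{enumerate}
\item If $t\sim an\log n$, the total variation distance tends to $1$ for
$a<1/(2w)$ and to $0$ for $a>1/(2w)$. Here $1/(2w)=0.1618\ldots$.
\item Let $t=(n\log n)/w+a_nn$. If $a_n\to-\infty$, the separation tends to
$1$ and the uniform distance to infinity. If $a_n\to\infty$, both tend to $0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By monotonicity we may assume that $k\to\infty$. In (2), $n\eps$ tends to
infinity in the first case and to zero in the second, so the claims follow
from Theorem~\ref{tmax}.

If $a>1/(2w)$, choose $\eta$ so that $n\eps^{2-2\eta}\to0$. Then
Proposition~\ref{plevel} gives $\|\rho_t-1\|_2\to0$.

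If $a<1/(2w)$, then $n\eps^2\to\infty$. We use $L_t$ as a test statistic, and
bound its variance by Wilson's martingale method \cite{Wi}, as suggested in
\cite{MPS}. By Plancherel's formula and Lemma~\ref{lone},
$$\|L_t\|_2^2=\frac{n-1}{n^2}\sum_{x,y}K_t(x,y)^2$$
lies between $cn\eps^2$ and $Cn\eps^2$. Under the uniform distribution, $L_t$
has mean $0$ and variance $\|L_t\|_2^2$. Under $P_t$ it has mean
$\|L_t\|_2^2$. The conditional expectation of $L_t(\pi_t)$ given the first $s$
steps has the form $\sum_x\psi_s(x,\pi_s(x))$. Since $K_t(x,\cdot)$ has sum
zero, Lemma~\ref{lone} gives $|\psi_s|\le C\eps_t\eps_{t-s}$. A step moves at
most two cards, so the increments of this martingale are
$O(\eps_t\eps_{t-s})$. The variance under $P_t$ is therefore at most
$C\eps_t^2\sum_s\eps_{t-s}^2=O(n\eps^2)$. By Chebyshev's inequality, the event
$L_t>\frac12\|L_t\|_2^2$ has probability tending to $1$ under $P_t$, and to
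$0$ under the uniform distribution.
\end{proof}

\section*{Frequently used notations}

\begin{tabular}{ll}
Notation & Definition\\[4pt]
$k$ & $t/n$, the number of passes\\
$P_t$, $N_t$, $\rho_t$ & the distribution of $\pi_t$; $n^tP_t$; $n!P_t$\\
$\zeta$, $w$ & the leading root of $e^z=1+z$; $1+\Re\zeta$\\
$K_t$ & the bias of one card\\
$\eps_t$, $\theta_t$, $\Phi_\theta$ & the size, phase and limiting shape of $K_t$\\
$L_t(\sigma)$ & $(1-1/n)\sum_xK_t(x,\sigma(x))$\\
$b_t(\sigma)$ & $\sgn(\sigma)(2/n-1)^t$\\
$\rho^\pm_{t,r}$ & the Fourier components of level $r$\\
$p(P)$, $\sites(P)$, $\wt(P)$ & the token count, sites and weight of a cluster\\
$M(\theta)$ & the maximum of $\int\Phi_\theta\,d\mu$ over permutons
\end{tabular}

\begin{thebibliography}{99}
\bibitem{AD} D. Aldous and P. Diaconis, Shuffling cards and stopping times,
{\it Amer. Math. Monthly} 93 (1986), 333--348.
\bibitem{BLVZ} A. Bj\"orner, L. Lov\'asz, S. T. Vre\'cica and R. T.
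\v Zivaljevi\'c, Chessboard complexes and matching complexes,
{\it J. London Math. Soc.} 49 (1994), 25--39.
\bibitem{Do} R. L. Dobrushin, Estimates of semi-invariants for the Ising model
at low temperatures, {\it Amer. Math. Soc. Transl. Ser. 2} 177 (1996), 59--81.
\bibitem{FOW} L. Flatto, A. M. Odlyzko and D. B. Wales, Random shuffles and
group representations, {\it Ann. Probab.} 13 (1985), 154--178.
\bibitem{FH} J. Friedman and P. Hanlon, On the Betti numbers of chessboard
complexes, {\it J. Algebraic Combin.} 8 (1998), 193--203.
\bibitem{Ga} M. K. Ganapathy, Robust mixing, {\it Electron. J. Probab.} 12
(2007), 262--299.
\bibitem{GM} D. Goldstein and D. Moews, The identity is the most likely
exchange shuffle for large $n$, {\it Aequationes Math.} 65 (2003), 3--30;
arXiv:math/0010066.
\bibitem{Mi} I. Mironov, (Not so) random shuffles of RC4, {\it CRYPTO 2002},
Lecture Notes in Comput. Sci. 2442, Springer, 2002, 304--319.
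\bibitem{MPS} E. Mossel, Y. Peres and A. Sinclair, Shuffling by semi-random
transpositions, {\it Proc. 45th IEEE FOCS} (2004), 572--581;
arXiv:math/0404438.
\bibitem{Pi} R. G. Pinsky, Cyclic to random transposition shuffles,
arXiv:1204.2081.
\bibitem{RB} D. P. Robbins and E. D. Bolker, The bias of three pseudo-random
shuffles, {\it Aequationes Math.} 22 (1981), 268--292.
\bibitem{SZ} L. Saloff-Coste and J. Z\'u\~niga, Convergence of some time
inhomogeneous Markov chains via spectral techniques,
{\it Stochastic Process. Appl.} 117 (2007), 961--979.
\bibitem{SS} F. Schmidt and R. Simion, Card shuffling and a transformation on
$S_n$, {\it Aequationes Math.} 44 (1992), 11--34.
\bibitem{Vi} C. Villani, {\it Optimal Transport: Old and New}, Springer, 2009.
\bibitem{Wi} D. B. Wilson, Mixing times of lozenge tiling and card shuffling
Markov chains, {\it Ann. Appl. Probab.} 14 (2004), 274--325.
\end{thebibliography}

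\end{document}
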